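\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\arccosh}{arccosh}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\one}{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{define}[theorem]{Definition}
\newtheorem{predl}[theorem]{Proposition}
\newtheorem{sled}[theorem]{Corollary}

\begin{document}

\title{Coexact $1$-Laplacian spectral gap, conformal dimension\\ and quasiconvexity of subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

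\begin{abstract}
Let $\Gamma$ be given by a finite presentation whose Cayley complex has no non-zero square-summable $2$-cycle. All torsion-free one-relator groups are of this kind. We prove a Kesten-type criterion: \emph{the coexact $1$-Laplacian has a spectral gap if and only if $\Gamma$ is hyperbolic and its boundary has conformal dimension less than $2$.}

The same threshold governs subgroups: \emph{in any hyperbolic group of conformal dimension less than $2$, every finitely generated subgroup is quasiconvex.} The argument also shows that a finitely generated Kleinian group, in any dimension, is convex cocompact if its critical exponent is less than $2$ and the injectivity radius of the quotient is bounded from below. The number $2$ is optimal in all three statements.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}
\label{sec:intro}

Fix a finite presentation of a group $\Gamma$, and let $X$ be its Cayley $2$-complex. The vertex set of $X$ is $\Gamma$. We write $E$ and $F$ for the sets of edges and faces, each taken with one orientation. Chains are identified with cochains, so the coboundary $d$ and the boundary $\partial$ are bounded, mutually adjoint operators between the spaces $\ell^2(\Gamma)$, $\ell^2(E)$ and $\ell^2(F)$. Let $\ell^2_{0,c}(E)$ be the closure in $\ell^2(E)$ of the finitely supported $1$-cycles. On this space the Hodge Laplacian $\Delta_1$ equals $\partial d$.

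\begin{define}[\cite{D25}]
The group $\Gamma$ has a \emph{coexact $1$-Laplacian spectral gap} if the restriction of $\Delta_1$ to $\ell^2_{0,c}(E)$ is invertible.
\end{define}

An equivalent condition is that $\partial\colon\ell^2(F)\to\ell^2(E)$ has closed range. It does not depend on the presentation \cite{D25,HLWZ}. Call an element of the kernel of this operator an \emph{$\ell^2$-cycle}. Then $\Delta_2=d\partial$ is invertible on $\ell^2(F)$ exactly when there is a gap and $X$ has no non-zero $\ell^2$-cycle.

For functions, Kesten's theorem \cite{K59} identifies the spectral gap with a geometric property, non-amenability. Dubashinskiy \cite{D25} looked for a counterpart on $1$-cochains. He proved that an infinite group with a coexact gap has exponential growth or is virtually $\Z$. Hua, Lin, Wang and Zhang \cite{HLWZ} then showed that there is no gap for the Baumslag--Solitar groups $\mathrm{BS}(1,m)$, $m\ge2$, nor for amenable groups with $b_1\ge2$. These results give necessary conditions. We give one that is necessary and sufficient in the absence of $\ell^2$-cycles.

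For a hyperbolic group, $\Confdim\partial\Gamma$ denotes the Ahlfors regular conformal dimension of the boundary. It is the infimum of those $Q$ for which some Ahlfors $Q$-regular metric on $\partial\Gamma$ is quasisymmetric to a visual metric. For elementary groups we set it equal to $0$.

\begin{theorem}
\label{th:kesten}
The following are equivalent:
\begin{enumerate}
\item[(i)] $\Gamma$ has a coexact $1$-Laplacian spectral gap, and $X$ has no non-zero $\ell^2$-cycle;
\item[(ii)] $X$ is contractible, $\Gamma$ is hyperbolic, and $\Confdim\partial\Gamma<2$.
\end{enumerate}
\end{theorem}

Our main result says that this threshold controls every subgroup. It needs no assumption on presentations, and torsion is allowed.

\begin{theorem}
\label{th:lqc}
Let $\Gamma$ be a hyperbolic group with $\Confdim\partial\Gamma<2$. Then every finitely generated subgroup of $\Gamma$ is quasiconvex.
\end{theorem}

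Quasiconvex subgroups of a hyperbolic group are hyperbolic, and the intersection of two of them is quasiconvex. So the two theorems give:

\begin{sled}
If $\Delta_2$ is invertible on $\ell^2(F)$, then every finitely generated subgroup of $\Gamma$ is undistorted, hyperbolic and finitely presented. The intersection of any two such subgroups is finitely generated.
\end{sled}

The proof of Theorem~\ref{th:lqc} also works when the ambient space has no cocompact group of isometries. For a group $H$ acting on a metric space with base point $o$, let $\delta(H)$ be the critical exponent of the series $\sum_{h\in H}e^{-s\dist(o,ho)}$.

\begin{theorem}
\label{th:klein}
Let a finitely generated group $H$ act by isometries on a $\mathrm{CAT}(-1)$ space $Y$. Assume that
\begin{equation}
\label{eq:mult}
M(R):=\sup_{y\in Y}\card\{h\in H\colon \dist(y,hy)\le R\}<\infty\qquad\text{for every }R.
\end{equation}
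If $\delta(H)<2$, then the orbits of $H$ are quasiconvex.

In particular, a finitely generated discrete group $H$ of isometries of $\HH^n$ with $\delta(H)<2$ is convex cocompact in each of two cases: $H$ is torsion-free and the injectivity radius of $\HH^n/H$ is bounded from below; or $H$ is contained in a cocompact lattice.
\end{theorem}

In $\HH^3$, finitely generated groups with $\delta<2$ are geometrically finite. This follows from work of Canary \cite{C92} and Bishop and Jones \cite{BJ97}, together with the tameness theorem. Kapovich \cite{K09} asked whether the same holds in $\HH^n$. Liu and Wang \cite{LW23} proved convex cocompactness when $\delta$ is smaller than a constant below $1/2$ that depends on $n$. Theorem~\ref{th:klein} answers Kapovich's question in every dimension, with the sharp exponent, for quotients of bounded geometry. It does not cover quotients with cusps or with arbitrarily short closed geodesics, whereas \cite{LW23} has no assumption on the injectivity radius.

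Quasiconvexity of all finitely generated subgroups has usually been derived from combinatorial curvature conditions. Examples are the perimeter method of McCammond and Wise \cite{MW05}, and negative immersions for one-relator groups \cite{LW24,L25}. When the boundary is planar, Ha\"issinsky \cite{H15} showed that conformal dimension less than $2$ makes the group virtually Kleinian, and then Theorem~\ref{th:lqc} follows from $3$-manifold theory. We do not know of an earlier proof without planarity. The implication (ii)$\Rightarrow$(i) of Theorem~\ref{th:kesten} is close to known vanishing theorems for higher $\ell^p$-cohomology of hyperbolic groups, see \cite{B16}; we include a direct proof.

All three theorems go through functions whose energy decays exponentially. For an edge $e$ of a Cayley graph, let $|e|$ be its distance from the identity. Put
\[
\E:=\Bigl\{\omega\colon E\to\R\ \Big|\ \sum_{e\in E}e^{2a|e|}\omega(e)^2<\infty\text{ for some }a>0\Bigr\},
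\]
\[
\A:=\{u\colon\Gamma\to\R\mid du\in\E\}.
\]
A geodesic has at most $2k+2$ edges within distance $k$ of the identity. Hence the oscillation of $u\in\A$ along a geodesic tends to $0$ as the geodesic moves away from the identity. If $\Gamma$ is hyperbolic, each $u\in\A$ therefore extends continuously to $\overline\Gamma=\Gamma\cup\partial\Gamma$.

\begin{predl}
\label{predl:sep}
For a hyperbolic group, $\A$ separates the points of $\partial\Gamma$ if and only if $\Confdim\partial\Gamma<2$.
\end{predl}

This is essentially contained in the work of Bourdon and Pajot \cite{BP03} and of Bourdon and Kleiner \cite{BK15}; the deduction is in the Appendix. Our new tool is the following statement.

\begin{lemma}[on finiteness]
\label{lemma:finite}
Let a finitely generated group $H$ act by isometries on a geodesic hyperbolic space $Y$, and let $o\in Y$. Suppose that there are $a,c,C,L>0$ with the following property. For every geodesic $[p,q]$ of length at least $L$, with $p,q\in Ho$ and with midpoint $x$, there is a function $u\colon Y\to\R$ such that
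\begin{equation}
\label{eq:test1}
|u(p)-u(q)|\ge c
\end{equation}
and, whenever $\dist(y,y')\le1$,
\begin{equation}
\label{eq:test2}
\Bigl(\sum_{h\in H}|u(hy)-u(hy')|^2\Bigr)^{1/2}\le Ce^{-a\dist(x,Hy)}.
\end{equation}
Then the orbit $Ho$ is quasiconvex.
\end{lemma}

Section~\ref{sec:motivation} explains where the number $2$ comes from; no proof depends on it. In Section~\ref{sec:tents} we prove Lemma~\ref{lemma:finite} and deduce Theorems~\ref{th:lqc} and~\ref{th:klein}. Theorem~\ref{th:kesten} is proved in Section~\ref{sec:spectral}. Section~\ref{sec:examples} contains examples and shows that the statements are sharp. The Appendix contains the proofs of Proposition~\ref{predl:sep} and of an orbit counting lemma.

\medskip

\noindent{\bf Some notation.} The Gromov product is
\[
(p|q)_x=\tfrac12\bigl(\dist(x,p)+\dist(x,q)-\dist(p,q)\bigr).
\]
In a geodesic hyperbolic space we fix $\eta\ge0$ such that, for all points and all geodesics,
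\begin{equation}
\label{eq:hyp}
\begin{gathered}
(p|q)_x\ge\min\{(p|w)_x,(w|q)_x\}-\eta,\\
(p|q)_x\le\dist(x,[p,q])\le(p|q)_x+2\eta .
\end{gathered}
\end{equation}
The indicator of a cell $\sigma$ is $\one_\sigma$. The $1$-chain of an oriented edge path $\gamma$ is $f_\gamma$.

\section{Motivation: counting functions of finite energy}
\label{sec:motivation}

Take a smooth function on the closed ball model of $\HH^n$. At hyperbolic distance $r$ from the centre, its gradient is $O(e^{-r})$. So its restriction to an orbit of $H$ has finite Dirichlet energy as soon as $\sum_h e^{-2\dist(o,ho)}<\infty$. This is the source of the threshold $2$. Any point of $\HH^n$ can serve as the centre, which gives a large supply of such functions.

On the other hand, a function of finite energy on $H$ defines a $1$-cocycle with values in $\ell^2(H)$, and a cocycle is determined by its values on generators. If $H$ has $r$ generators, these cocycles form a space of von Neumann dimension at most $r$. If the convex core is not compact, we place centres further and further out in it and obtain too many independent cocycles.

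This is the scheme of Ahlfors' finiteness theorem \cite{A64}, with $\ell^2$-cocycles in place of cocycles with values in polynomials. For other group-theoretic uses of the dimension of spaces of $\ell^2$-cocycles, see Peterson and Thom \cite{PT11}.

For an abstract group there is no ball model to begin with. The spectral gap supplies the required functions, in the form of angles measured around the faces of $X$.

\section{Tents and dimension}
\label{sec:tents}

Let $Y$, $H$ and $o$ be as in Lemma~\ref{lemma:finite}, and put $\rho(y):=\dist(y,Ho)$. This function is $H$-invariant and $1$-Lipschitz. A \emph{$B$-tent of height $T$} is a geodesic $[p,q]$ of length $2T$, with $p,q\in Ho$, whose midpoint $x$ satisfies $\rho(x)\ge T-B$. Along such a geodesic,
\begin{equation}
\label{eq:tent}
T-\dist(x,y)-B\le\rho(y)\le T-\dist(x,y).
\end{equation}

\begin{lemma}
\label{lemma:tent}
There is $B=B(\eta)$ such that, if $Ho$ is not quasiconvex, then there are $B$-tents of arbitrarily large height.
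\end{lemma}

\noindent{\bf Proof.}
There are geodesics $[\alpha,\beta]$, with $\alpha,\beta\in Ho$, on which the maximum $T$ of $\rho$ is as large as we wish. Let it be attained at $z$. Choose $p\in Ho$ with $\dist(z,p)\le T+1$. Since $(\alpha|\beta)_z=0$, by \eqref{eq:hyp} we may assume that $(p|\beta)_z\le\eta$.

Let $y\in[z,\beta]$ be at distance $\kappa:=4\eta+3$ from $z$. Such a point exists when $T\ge\kappa$. Then $(p|y)_z\le(p|\beta)_z\le\eta$. Since $\rho(y)\le T$, there is $q\in Ho$ with $\dist(y,q)\le T+1$. We also have $\dist(z,q)\ge T$, so
\[
(q|y)_z\ge\tfrac12\bigl(T+\kappa-(T+1)\bigr)>2\eta .
\]
By \eqref{eq:hyp}, $\min\{(p|q)_z,(q|y)_z\}\le(p|y)_z+\eta\le2\eta$. Hence $(p|q)_z\le2\eta$, and $[p,q]$ passes within $4\eta$ of $z$.

Both $\dist(z,p)$ and $\dist(z,q)$ lie between $T$ and $T+\kappa+1$. Therefore the half-length of $[p,q]$ differs from $T$ by an amount bounded in terms of $\eta$, and the distance from its midpoint to $z$ is bounded in terms of $\eta$ as well. Since $\rho(z)=T$, the geodesic $[p,q]$ is a $B$-tent.
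$\blacksquare$

\medskip

We recall a standard fact about von Neumann dimension, see \cite[Chapters 1 and 8]{L02}. Let $W\subset\ell^2(H)^m$ be a closed subspace invariant under left translations, and let $P$ be the orthogonal projection onto it. Let $\eps_j\in\ell^2(H)^m$ be the indicator of the identity in the $j$th summand. Then
\[
\dim_HW:=\sum_{j=1}^m\|P\eps_j\|^2 .
\]
\emph{If $W$ is the closed span of the translates of $r$ vectors, then $\dim_HW\le r$.} Indeed, convolution with these vectors defines a closable equivariant operator from $\ell^2(H)^r$ to $W$ with dense range, and one takes its polar decomposition.

\medskip

\noindent{\bf Proof of Lemma~\ref{lemma:finite}.}
Suppose that $Ho$ is not quasiconvex. By Lemma~\ref{lemma:tent} there are $B$-tents $[p_i,q_i]$, $i=1,2,\dots$, whose heights satisfy $T_1\ge L$ and $T_{i+1}\ge T_i+1$. Let $x_i$ be their midpoints, and let $u_i$ be the functions given by the hypothesis.

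Fix $m$. For $y\in Y$, let $\Phi(y)$ be the $m$-tuple of functions on $H$ given by
\[
\Phi(y)_j(h):=u_j(h^{-1}y),\qquad j=1,\dots,m .
\]
Then $\Phi(gy)$ is the left translate of $\Phi(y)$ by $g$. By \eqref{eq:test2}, applied along a geodesic, every difference $\Phi(y)-\Phi(y')$ lies in $\ell^2(H)^m$.

Let $W$ be the closed span of these differences for $y,y'\in Ho$. Let $s_1,\dots,s_r$ generate $H$. By telescoping, $W$ is the closed span of the translates of the $r$ vectors $\Phi(s_ko)-\Phi(o)$. Thus
\begin{equation}
\label{eq:upper}
\dim_HW\le r .
\end{equation}

To bound the dimension from below, consider the vectors
\[
t_i:=\Phi(p_i)-\Phi(q_i)\in W,\qquad i=1,\dots,m,
\]
and denote their components by $t_{ij}\in\ell^2(H)$. By \eqref{eq:test1},
\[
|\langle t_i,\eps_i\rangle|=|u_i(p_i)-u_i(q_i)|\ge c .
\]

We now estimate $\|t_{ij}\|$. For integers $k$ with $0\le k<2T_i$, let $y_k\in[p_i,q_i]$ be the point at distance $k$ from $p_i$, and put $\tau_k:=\min\{k,2T_i-k\}$. By \eqref{eq:tent}, $\rho(y_k)\in[\tau_k-B,\tau_k]$ and $\rho(x_j)\in[T_j-B,T_j]$. Since $\rho$ is invariant and $1$-Lipschitz,
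\[
\dist(x_j,Hy_k)\ge|\rho(x_j)-\rho(y_k)|\ge|T_j-\tau_k|-B .
\]
All the $\tau_k$ lie in $[0,T_i]$, and each half-open interval of length $1$ contains $\tau_k$ for at most two values of $k$. Summing \eqref{eq:test2} along the tent, we get
\[
\|t_{ij}\|\le Ce^{aB}\sum_ke^{-a|T_j-\tau_k|}\le C_1e^{-a\max\{T_j-T_i,\,0\}},
\]
where $C_1$ depends only on $a$, $B$ and $C$. Consequently
\[
\|t_i\|^2\le C_1^2\Bigl(i+\sum_{j>i}e^{-2a(j-i)}\Bigr)\le C_2\,i ,
\]
with $C_2$ independent of $i$ and $m$.

Since $t_i\in W$, we have $c\le|\langle t_i,P\eps_i\rangle|\le\|t_i\|\,\|P\eps_i\|$. Therefore
\[
\dim_HW=\sum_{i=1}^m\|P\eps_i\|^2\ge\frac{c^2}{C_2}\sum_{i=1}^m\frac1i .
\]
For large $m$ this contradicts \eqref{eq:upper}.
$\blacksquare$

\medskip

To apply the Lemma in a Cayley graph, we first make separation uniform.

\begin{lemma}
\label{lemma:uniform}
Let $\Gamma$ be hyperbolic, and suppose that $\A$ separates the points of $\partial\Gamma$. Then there are $v_1,\dots,v_N\in\A$ and $c,L_0>0$ such that
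\[
\max_k|v_k(p)-v_k(q)|\ge c
\]
for every geodesic $[p,q]$ through the identity whose endpoints $p,q\in\Gamma$ are at distance at least $L_0$ from the identity.
\end{lemma}

\noindent{\bf Proof.}
The pairs of ends of bi-infinite geodesics through the identity form a compact subset of $\partial\Gamma\times\partial\Gamma$ that misses the diagonal. So there are finitely many $v_k\in\A$ and $c>0$ with $\max_k|v_k(\xi)-v_k(\xi')|\ge2c$ on this set. If no $L_0$ worked, a subsequence of counterexamples would converge to a bi-infinite geodesic through the identity. This would contradict the continuity of the $v_k$ on $\overline\Gamma$.
$\blacksquare$

\medskip

\noindent{\bf Proof of Theorem~\ref{th:lqc}.}
By Proposition~\ref{predl:sep}, we may take $v_1,\dots,v_N$ from Lemma~\ref{lemma:uniform}. Choose $a>0$ with $\sum_ee^{2a|e|}dv_k(e)^2<\infty$ for all $k$, and extend the $v_k$ affinely over the edges.

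Let $H\le\Gamma$ be finitely generated. We apply Lemma~\ref{lemma:finite} to the Cayley graph $Y$ of $\Gamma$, with $o$ the identity and $L=2L_0+1$. Given $[p,q]$, let $g$ be a vertex on it within $1/2$ of the midpoint $x$. For a suitable $k$, the function $u(z):=v_k(g^{-1}z)$ satisfies \eqref{eq:test1}.

Let $\dist(y,y')\le1$. A geodesic from $y$ to $y'$ is contained in at most two edges, each within distance $1$ of $y$. If $e$ is one of them, then the edges $he$, $h\in H$, are distinct and lie at distance at least $\dist(x,Hy)-2$ from $g$. Hence
\[
\sum_{h\in H}du(he)^2\le e^{4a}e^{-2a\dist(x,Hy)}\sum_{e'\in E}e^{2a|e'|}dv_k(e')^2 .
\]
This gives \eqref{eq:test2}.
$\blacksquare$

\medskip

In Theorem~\ref{th:klein}, the exponent $\delta(H)$ controls orbit growth from one base point, whereas \eqref{eq:test2} needs a bound that is uniform over $Y$. The next lemma provides it. Its proof is in the Appendix.

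\begin{lemma}
\label{lemma:count}
Let $H$ act by isometries on a geodesic hyperbolic space $Y$, and assume \eqref{eq:mult}. If $s>\delta(H)$ and $s>0$, then there is $C$ such that
\[
\card\{h\in H\colon\dist(x,hy)\le R\}\le Ce^{sR}\qquad\text{for all }x,y\in Y,\ R\ge0 .
\]
\end{lemma}

\noindent{\bf Proof of Theorem~\ref{th:klein}.}
Nica and \v Spakula \cite{NS16} proved that any four points of a $\mathrm{CAT}(-1)$ space satisfy
\begin{equation}
\label{eq:strong}
e^{-(z|q)_x}\le e^{-(z|z')_x}+e^{-(z'|q)_x}.
\end{equation}
Let $[p,q]$ have length at least $2$ and midpoint $x$, and put $u(z):=e^{-(z|q)_x}$. Then $u(p)=1$ and $u(q)\le e^{-1}$, which gives \eqref{eq:test1}. If $\dist(z,z')\le1$, then by \eqref{eq:strong}
\[
|u(z)-u(z')|\le e^{-(z|z')_x}\le e^{1-\dist(x,z)}.
\]
Fix a positive $s$ with $\delta(H)<s<2$. By Lemma~\ref{lemma:count},
\[
\sum_{h\in H}e^{-2\dist(x,hy)}\le C\sum_{k\ge\lfloor\dist(x,Hy)\rfloor}e^{s(k+1)-2k}\le C'e^{-(2-s)\dist(x,Hy)}.
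\]
So \eqref{eq:test2} holds with $a=1-s/2$, and Lemma~\ref{lemma:finite} applies.

In $\HH^n$, condition \eqref{eq:mult} follows from a lower bound on the injectivity radius by comparing volumes of balls. It also holds for a cocompact lattice, and hence for its subgroups. Finally, a discrete group of isometries of $\HH^n$ with a quasiconvex orbit is convex cocompact.
$\blacksquare$

\section{Spectral and homological argument}
\label{sec:spectral}

By Proposition~\ref{predl:sep}, in proving Theorem~\ref{th:kesten} we may replace the inequality $\Confdim\partial\Gamma<2$ by the condition that $\A$ separates the points of $\partial\Gamma$.

\medskip

\noindent{\bf Proof of Theorem~\ref{th:kesten}, (i)$\Rightarrow$(ii).}
By assumption, there is $\eps>0$ with $\|\partial h\|_2^2\ge\eps\|h\|_2^2$ for all $h\in\ell^2(F)$. In particular $H_2(X;\Z)=0$. Since $X$ is simply connected and two-dimensional, it is contractible.

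Let $\gamma$ be a simple loop, and let $h$ be a finite integer chain with $\partial h=f_\gamma$. Because $h$ takes integer values,
\[
\|h\|_1\le\|h\|_2^2\le\eps^{-1}\|f_\gamma\|_2^2=\eps^{-1}\operatorname{length}\gamma .
\]
Every finite integer $1$-cycle is a sum of simple loops whose lengths add up to its $\ell^1$-norm. So $\Gamma$ satisfies a linear homological isoperimetric inequality. By a theorem of Gersten \cite{G96}, a finitely presented group with this property is hyperbolic.

It remains to prove separation. For a face $\sigma$, put
\[
\omega_\sigma:=\partial\Delta_2^{-1}\one_\sigma,\qquad\text{so that}\qquad d\omega_\sigma=\one_\sigma .
\]
As in \cite{D25}, we approximate the inverse by polynomials. With $\lambda=\|\Delta_2\|$ we have $\Delta_2^{-1}=\lambda^{-1}\sum_{n\ge0}(1-\Delta_2/\lambda)^n$. The $n$th term has norm at most $(1-\eps/\lambda)^n$, and it enlarges supports by a distance $O(n)$. So the $\ell^2$-norm of $\omega_\sigma$ outside the $R$-neighbourhood of $\sigma$ decays exponentially in $R$. That is, there are $a,C>0$ such that
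\begin{equation}
\label{eq:decay}
\sum_{e\in E}e^{2a\dist(\sigma,e)}\omega_\sigma(e)^2\le C^2\qquad\text{for all }\sigma\in F .
\end{equation}
In particular, $\omega_\sigma\in\E$.

Suppose that $\A$ fails to separate two distinct boundary points. Join them by a bi-infinite geodesic $\gamma=(x_n)_{n\in\Z}$. Then
\begin{equation}
\label{eq:nosep}
\langle du,f_\gamma\rangle=0\qquad\text{for all }u\in\A .
\end{equation}
Define a $2$-chain by $h(\sigma):=\langle\omega_\sigma,f_\gamma\rangle$. By \eqref{eq:decay} these sums converge absolutely, and $h(\sigma)\to0$ as $\dist(\sigma,\gamma)\to\infty$. We establish two further properties of $h$.

\smallskip

\emph{The chain $h$ takes integer values.} Every loop bounds a finite integer chain, and the sum of $\omega_\sigma$ along the loop is the coefficient of $\sigma$ in that chain. So there is a function $\theta\colon\Gamma\to\R/\Z$ with $d\theta=\omega_\sigma\bmod\Z$. The differentials of $\cos2\pi\theta$ and $\sin2\pi\theta$ are bounded pointwise by $2\pi|\omega_\sigma|$, so both functions belong to $\A$. By \eqref{eq:nosep}, $\theta$ has the same limit at the two ends of $\gamma$. The difference of these limits is $h(\sigma)\bmod\Z$. Hence $h(\sigma)\in\Z$.

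\smallskip

\emph{We have $\partial h=f_\gamma$.} For an edge $e$, consider the cochain
\[
\one_e-\sum_{\sigma\in F}(d\one_e)(\sigma)\,\omega_\sigma ,
\]
in which the sum is finite. It belongs to $\E$ and is annihilated by $d$. Since $X$ is simply connected, it equals $du$ for some $u\in\A$. Pairing it with $f_\gamma$ and using \eqref{eq:nosep}, we get $f_\gamma(e)=\langle d\one_e,h\rangle=(\partial h)(e)$.

\smallskip

Since $h$ is integer-valued and tends to $0$ away from $\gamma$, there is $R$ such that all faces in its support lie in the $R$-neighbourhood of $\gamma$. We show that $f_\gamma$ cannot bound there. We use a nearest-point coordinate on this neighbourhood, like the one on the tube around a loop in \cite{D25}.

For a vertex $v$, choose a nearest vertex $x_{n(v)}$ of $\gamma$. Put $\chi(v):=1$ if $n(v)>0$, and $\chi(v):=0$ otherwise. Let $\psi$ be equal to $d\chi$ on the edges with both endpoints within $R$ of $\gamma$, and to $0$ elsewhere. For such an edge, the values of $n$ at its endpoints differ by at most $2R+1$. So $\psi$ vanishes outside a bounded neighbourhood of $x_0$, and thus has finite support. On the boundary of any face in the support of $h$ we have $\psi=d\chi$, so $d\psi$ vanishes on that face. Therefore
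\[
1=\langle\psi,f_\gamma\rangle=\langle\psi,\partial h\rangle=\langle d\psi,h\rangle=0,
\]
a contradiction.
$\blacksquare$

\medskip

\noindent{\bf Proof of Theorem~\ref{th:kesten}, (ii)$\Rightarrow$(i).}
Fix a face $\sigma$. Our first goal is to find $\omega\in\E$ with $d\omega=\one_\sigma$. Since $X$ is contractible, there is some $b\colon E\to\R$ with $db=\one_\sigma$. For each ordered pair of vertices choose a geodesic $[p,x]$, and let $\beta(p,x)$ be the sum of $b$ along it. Then there are constants $C$ and $R$ with the following property. For every vertex $p$ and every edge $e$ from $x$ to $y$,
\begin{equation}
\label{eq:ladder}
|\beta(p,x)+b(e)-\beta(p,y)|\le C,
\end{equation}
and the left-hand side vanishes if $\dist(\sigma,[p,y])>R$.

Indeed, by hyperbolicity, $[p,x]$ and $[p,y]$ stay at bounded distance from each other when parametrized by arc length from $p$. So the loop that they form with $e$ is a sum of loops of bounded length, one for each step along $[p,y]$. Up to translation there are finitely many such short loops. Hence each of them bounds a chain with bounded coefficients, supported at bounded distance from it. The sum of $b$ along a short loop is the coefficient of $\sigma$ in this chain. Only boundedly many steps of a geodesic are close to $\sigma$, and the claim follows.

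The same estimate holds for every choice of geodesics, in particular for reversed ones. Moving $p$ to $p'$ one edge at a time, we obtain
\begin{equation}
\label{eq:base}
\sup_{x\in\Gamma}|\beta(p,x)-\beta(p',x)|<\infty\qquad\text{for fixed }p,p'\in\Gamma .
\end{equation}

Each point of $\partial\Gamma$ has an open neighbourhood in $\overline\Gamma$ such that every geodesic between two of its vertices stays more than $R$ away from $\sigma$. Cover $\overline\Gamma$ by open sets $U_1,\dots,U_N$, each of which is either such a neighbourhood or a single vertex. Pick a vertex $p_i\in U_i$.

The space $\A$ is an algebra. It contains the constants and the finitely supported functions, and it separates the points of $\partial\Gamma$. So it is dense in $C(\overline\Gamma)$ by the Stone--Weierstrass theorem. It is also stable under composition with Lipschitz functions. Take a continuous partition of unity subordinate to the cover, and approximate its members within $1/(4N)$ by elements of $\A$. Subtract $1/(4N)$ from each, take positive parts, and divide by their sum, which is at least $1/2$. We obtain $\varphi_1,\dots,\varphi_N\in\A$ with $\sum_i\varphi_i=1$ and with $\varphi_i=0$ outside $U_i$.

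Put $w(x):=\sum_i\varphi_i(x)\beta(p_i,x)$ and $\omega:=b-dw$. Then $d\omega=\one_\sigma$. Using $\sum_i\varphi_i=1$ and $\sum_id\varphi_i=0$, we find for an edge $e$ from $x$ to $y$ that
\begin{multline*}
\omega(e)=\sum_i\varphi_i(y)\bigl(\beta(p_i,x)+b(e)-\beta(p_i,y)\bigr)\\
-\sum_id\varphi_i(e)\bigl(\beta(p_i,x)-\beta(p_1,x)\bigr).
\end{multline*}
By the choice of the sets $U_i$ and the vanishing statement after \eqref{eq:ladder}, the first sum is zero for all but finitely many edges. By \eqref{eq:base}, the second sum is bounded by a constant times $\sum_i|d\varphi_i(e)|$. Thus $\omega\in\E$.

Do this for one face $\sigma$ in each $\Gamma$-orbit, and define an operator $G$ on finitely supported $2$-cochains by $G\one_{g\sigma}:=g\omega$. Then $dG$ is the identity. The operator $G$ is a finite matrix of right convolutions with components of elements of $\E$. Hyperbolic groups have the rapid decay property \cite{dH88}: for some $k$, the norm of convolution with $f$ on $\ell^2(\Gamma)$ is at most a constant times $\bigl(\sum_g(1+|g|)^{2k}|f(g)|^2\bigr)^{1/2}$. So $G$ extends to a bounded operator $\ell^2(F)\to\ell^2(E)$. Hence $d\colon\ell^2(E)\to\ell^2(F)$ is onto, and its adjoint $\partial$ is bounded from below. This is (i).
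$\blacksquare$

\medskip

\noindent{\bf Remark.} The passage from a spectral gap to quasiconvexity of subgroups does not use Proposition~\ref{predl:sep}. We derived separation directly from the gap, and separation is all that the proof of Theorem~\ref{th:lqc} requires.

\section{Examples}
\label{sec:examples}

\subsection{One-relator groups}

Dicks and Linnell \cite{DL07} showed that the Cayley complex of a one-relator presentation has no non-zero $\ell^2$-cycle when the relator is not a proper power. So Theorems~\ref{th:kesten} and~\ref{th:lqc} give:

\begin{sled}
A torsion-free one-relator group has a coexact $1$-Laplacian spectral gap if and only if it is hyperbolic with conformal dimension less than $2$. In that case all its finitely generated subgroups are quasiconvex.
\end{sled}

A closed orientable surface of genus at least $2$ has a fundamental group of conformal dimension $1$, so we recover the gap found in \cite{D25}. The groups $\mathrm{BS}(m,n)$ with $mn\ne0$ are not hyperbolic, so none of them has a gap. The solvable case was asked about in \cite{D25} and settled in \cite{HLWZ}.

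\subsection{Fuchsian buildings}

Let $I_{p,q}$ be the right-angled Fuchsian building whose chambers are $p$-gons, with $q$ chambers along each edge; here $p\ge5$ and $q\ge3$. Bourdon \cite{B97} proved that its boundary has conformal dimension
\[
1+\frac{\log(q-1)}{\arccosh\frac{p-2}{2}} .
\]
This number is less than $2$ exactly when $(q-1)+(q-1)^{-1}<p-2$, that is, when $q\le p-2$. In this range, every finitely generated subgroup of every cocompact lattice is quasiconvex. A torsion-free cocompact lattice has a finite aspherical presentation, so in this range it also has a coexact gap.

\subsection{Sharpness}

Let $\Gamma$ be the fundamental group of a closed hyperbolic $3$-manifold that fibres over the circle, and let $H$ be the fundamental group of the fibre. Then $\Confdim\partial\Gamma=2$ and $\delta(H)=2$. The subgroup $H$ is finitely generated and is not quasiconvex. So neither Theorem~\ref{th:lqc} nor Theorem~\ref{th:klein} extends to the value $2$.

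The condition on $\ell^2$-cycles cannot be removed from Theorem~\ref{th:kesten}. For a finitely presented group with property (T), the operator $\Delta_1$ is invertible \cite{BN20}. Thus $\mathrm{SL}_3(\Z)$ has a coexact gap although it is not hyperbolic. We do not have a characterization of the gap in the presence of $\ell^2$-cycles. Nor do we know whether the converse of Theorem~\ref{th:lqc} holds.

\section{Appendix: some technical proofs}

\noindent{\bf Proof of Proposition~\ref{predl:sep}.}
If $\Gamma$ is elementary, both conditions hold: for a two-ended group, take a function equal to $0$ near one end and to $1$ near the other. So let $\Gamma$ be non-elementary.

\emph{Conformal dimension less than $2$ implies separation.} We follow \cite{BP03}. Let $\varrho$ be an Ahlfors $Q$-regular metric on $\partial\Gamma$, with $Q<2$, that is quasisymmetric to a visual metric. Fix a large $R$. For $g\in\Gamma$, let $O_g$ be the set of ends of geodesic rays from the identity that pass within $R$ of $g$. These shadows have the following standard properties.
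\begin{itemize}
\item Shadows of adjacent vertices intersect.
\item For each $n$, the shadows with $|g|=n$ have uniformly bounded overlap.
\item In the visual metric, $O_g$ contains a ball of radius comparable to its diameter, and this diameter decays exponentially in $|g|$.
\end{itemize}
The last property also holds for $\varrho$. Indeed, quasisymmetric maps distort balls by a bounded amount, and on the uniformly perfect space $\partial\Gamma$ they are H\"older continuous \cite[Chapters 10 and 11]{He01}. Put $r_g:=\diam_\varrho O_g$. By Ahlfors regularity and bounded overlap, $\sum_{|g|=n}r_g^Q\le C$. Since $r_g\le Ce^{-c|g|}$, we get
\[
\sum_{|g|=n}r_g^2\le C'e^{-c(2-Q)n}.
\]
Given a $\varrho$-Lipschitz function $v$ on $\partial\Gamma$, choose points $\xi_g\in O_g$ and put $u(g):=v(\xi_g)$. For adjacent $g$ and $g'$, the difference $|u(g)-u(g')|$ is at most a constant times $r_g+r_{g'}$. So $u\in\A$, and its boundary value is $v$. Lipschitz functions separate points, and hence so does $\A$.

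\emph{Separation implies conformal dimension less than $2$.} Take $v_1,\dots,v_N$ from Lemma~\ref{lemma:uniform}, with a common exponent $a$. Their translates separate the points of $\partial\Gamma$, because every bi-infinite geodesic has a translate through the identity. For $1<p<2$, H\"older's inequality gives
\[
\sum_e|dv_k(e)|^p\le\Bigl(\sum_ee^{2a|e|}dv_k(e)^2\Bigr)^{p/2}\Bigl(\sum_ee^{-\frac{2ap}{2-p}|e|}\Bigr)^{1-p/2}.
\]
The right-hand side is finite when $p$ is close to $2$, since balls grow at most exponentially.

We now use the following theorem of Bourdon and Kleiner \cite{BK15}: \emph{if $\partial\Gamma$ is connected and its points are separated by continuous functions on $\overline\Gamma$ with $p$-summable differential, then $\Confdim\partial\Gamma\le p$.} This settles the one-ended case.

In general, $\Gamma$ is the fundamental group of a finite graph of groups with finite edge groups, whose vertex groups are finite or one-ended. The vertex groups are quasiconvex. So restriction maps $\A$ into the corresponding space of each of them, and they inherit separation. If $\Gamma$ is virtually free, its conformal dimension is $0$. Otherwise, by a theorem of Carrasco and Mackay \cite{CM22}, it is the maximum of $1$ and the conformal dimensions of the infinite vertex groups. In both cases it is less than $2$.
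$\blacksquare$

\medskip

\noindent{\bf Proof of Lemma~\ref{lemma:count}.}
The argument is a variant of Sullivan's shadow lemma \cite{S79}. Write
\[
N(x,y,R):=\card\{h\colon\dist(x,hy)\le R\},\qquad n(R):=\sup_{x,y}N(x,y,R).
\]
Then $n(R)\le M(2R)<\infty$ for $R\ge0$, and $n(R)=0$ for $R<0$. The function
\[
f(x):=\sum_{g\in H}e^{-s\dist(x,go)}
\]
is finite and positive. Fix $L>4\eta$ with $2e^{-s(L-4\eta)}\le1/2$.

Call a point $p$ \emph{heavy at $x$} if the terms with $(go|p)_x>L$ contribute more than half of $f(x)$. Suppose that some $p_0$ is heavy at $x$. Then $\dist(x,p_0)>L$; let $x'\in[x,p_0]$ be at distance $L$ from $x$. If $p$ is also heavy at $x$, then for some $g$ both $(go|p)_x$ and $(go|p_0)_x$ exceed $L$. Two applications of \eqref{eq:hyp} give $(p|x')_x\ge L-2\eta$, that is,
\[
\dist(x',p)\le\dist(x,p)-L+4\eta .
\]

Now fix $x$, $y$ and $R\ge0$, and consider the elements $h$ with $\dist(x,hy)\le R$. By the last inequality, at most $n(R-L+4\eta)$ of them make $hy$ heavy at $x$. Likewise, at most $n(R-L+4\eta)$ of them make $h^{-1}x$ heavy at $y$.

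Let $A_k$ be the set of the remaining elements with $k-1<\dist(x,hy)\le k$. Exchanging $x$ with $y$ and $h$ with $h^{-1}$ if necessary, we may assume that $f(x)\le f(y)$. For $h\in A_k$ put $G_h:=\{g\colon(go|h^{-1}x)_y\le L\}$. Since $h^{-1}x$ is not heavy at $y$,
\begin{equation}
\label{eq:shadow}
\sum_{g\in G_h}e^{-s\dist(x,hgo)}\ge e^{-sk}\sum_{g\in G_h}e^{-s\dist(y,go)}\ge\tfrac12e^{-sk}f(y).
\end{equation}

Suppose that a given $w\in H$ is written as $w=hg$, with $h\in A_k$ and $g\in G_h$. Then $(wo|x)_{hy}\le L$, so $hy$ lies within $L+2\eta$ of a fixed geodesic $[x,wo]$. Its distance from $x$ lies in $(k-1,k]$. Hence any two such points $hy$ are within $4L+8\eta+1$ of each other. So $w$ has at most $M_0:=M(4L+8\eta+1)$ representations of this form. Summing \eqref{eq:shadow} over $h\in A_k$, we get
\[
\tfrac12e^{-sk}f(y)\card A_k\le M_0f(x)\le M_0f(y).
\]
Thus $\card A_k\le2M_0e^{sk}$. Summing over $0\le k\le\lceil R\rceil$, we arrive at
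\[
n(R)\le C_0e^{sR}+2n(R-L+4\eta),
\]
with $C_0$ independent of $R$. By the choice of $L$, induction gives $n(R)\le2C_0e^{sR}$.
$\blacksquare$

\end{document}
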